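# Sharp $\sigma_k$ inequalities beyond the Gårding cones and on arbitrary closed three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ge, Wang and Wei proved the sharp inequalities between total $\sigma_k$- and $\sigma_l$-curvatures on $\mathbb S^n$ for conformal metrics with $\sigma_1,\dots,\sigma_{k-1}>0$. We prove them when $\sigma_1,\dots,\sigma_l\ge0$ and the sequence $1,\sigma_1,\dots,\sigma_k$ changes sign at most once at each point. Two sign changes cannot be allowed. For $n=3$, $k=2$ we also remove conformal flatness: the sharp inequalities hold on every closed three-manifold of nonnegative scalar curvature, as conjectured by Ge and Wang.

## 1. Introduction

Manifolds are closed and connected, of dimension $n\ge3$, and metrics are smooth. Let $A_g$ be the Schouten tensor, viewed as an endomorphism by means of $g$. Put $\sigma_j(g)=\sigma_j(A_g)$ and $F_j(g)=\int\sigma_j(g)\,dv_g$, so that $F_0$ is the volume. Define
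$$E_j=\frac{F_j}{n-2j}\quad(2j\ne n),\qquad E_{n/2}(e^{-2u}g_0)=-\int_0^1\!\!\int u\,\sigma_{n/2}(g_s)\,dv_{g_s}\,ds,$$
where $g_s=e^{-2su}g_0$ and $g_0$ is a reference metric. On $\mathbb S^n$ we take for $g_0$ the unit round metric, of volume $\omega_n$.

Let $\Gamma_j=\{\sigma_1,\dots,\sigma_j>0\}\subset\operatorname{Sym}(n)$, with $\Gamma_0=\operatorname{Sym}(n)$. Let $\mathcal C_j$ be the class of metrics with $A_g\in\Gamma_j$ everywhere, and $\mathcal C_j[g]=\mathcal C_j\cap[g]$.

For $0\le l<k\le n$ and $g\in[g_0]$ on $\mathbb S^n$, the sharp inequalities can be written together as
$$E_l(g)=E_l(r^2g_0)\quad\Longrightarrow\quad E_k(g)\ge E_k(r^2g_0).\tag{1}$$
If $2k,2l\ne n$, this says that the round metric minimizes $F_k/F_l^{(n-2k)/(n-2l)}$ for $2k<n$ and maximizes it for $2k>n$. The cases $2k=n$ and $2l=n$ are the Moser–Trudinger inequality and its reverse form.

### Previous results

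Guan and Wang [14] proved (1) in $\mathcal C_k$; see also [3, 4, 13]. Ge and Wang [9] treated $\mathcal C_1$ for $k=2$, $n\ge5$. The best general result is that of Ge, Wang and Wei [11, Theorem 1.1] (see also [12]):

> Inequality (1) holds in $\mathcal C_{k-1}[g_0]$, with equality exactly for metrics of constant curvature.

They show that it fails in $\mathcal C_{k-2}$ for $k=2$, and they expect the same for $k\ge3$. The stability results [7, 19, 20] and the extension to Einstein backgrounds for $k=2$, $n\ge5$ [25] all stay within $\mathcal C_{k-1}$.

Ge and Wang [10, Conjectures 3 and 4] conjectured, in connection with a question of Viaclovsky, that the two inequalities with $n=3$, $k=2$ hold on all three-manifolds of positive scalar curvature. The locally conformally flat case is proved in [11]. The general case is listed there as open, as is the mere boundedness from above of the two functionals on $\mathcal C_1[g]$ or $\mathcal C_2[g]$.

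### New results

Let $\Sigma_k$ be the set of $B\in\operatorname{Sym}(n)$ for which the sequence $1,\sigma_1(B),\dots,\sigma_k(B)$, with zeros omitted, changes sign at most once. Put
$$\Sigma_{k,l}=\Sigma_k\cap\overline{\Gamma}_l\ \supset\ \overline\Gamma_{k-1}.$$

**Theorem 1.** *Let $2\le k\le n$ and $0\le l<k$. Then (1) holds for every $g\in[g_0]$ on $\mathbb S^n$ with $A_g\in\Sigma_{k,l}$ everywhere. Equality holds if and only if $g$ has constant sectional curvature.*

For $l=k-1$ this only passes to the closure of the known cone. For every $l\le k-2$ it covers metrics outside that closure.

To see this, consider a hypersphere of revolution $g=dr^2+\varphi(r)^2g_{\mathbb S^{n-1}}$ with $|\varphi'|\le1$. Its Schouten tensor has the eigenvalue $\tau=(1-\varphi'^2)/(2\varphi^2)\ge0$ with multiplicity $n-1$, and one further eigenvalue $\lambda$. Hence
$$\sigma_j(g)=\tbinom{n-1}{j-1}\tau^{j-1}\big(\lambda+\tfrac{n-j}{j}\tau\big),$$
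and $A_g\in\Sigma_k$ for every $k$. So the case $l=0$ covers all these metrics, however negative their scalar curvature is. For $1\le l\le k-2$, deform the round sphere, keeping $\tau>0$, into a dumbbell whose scalar curvature is somewhere negative. Then $\min\lambda/\tau$ crosses the interval $(-\frac{n-l}{l},-\frac{n-k+1}{k-1})$. There Theorem 1 applies, although $\sigma_{k-1}$ is somewhere negative.

**Theorem 2.** *Every closed Riemannian three-manifold with $R_g\ge0$ satisfies*
$$\int_M\sigma_1(g)\,dv_g\int_M\sigma_2(g)\,dv_g\le\frac98\,\omega_3^2,\tag{2}$$
$$\operatorname{Vol}(g)^{1/3}\int_M\sigma_2(g)\,dv_g\le\frac34\,\omega_3^{4/3}.\tag{3}$$
*Inequality (3) also holds if one assumes instead that, at each point, $R_g>0$ or $\sigma_2(g)<0$. In each case equality holds if and only if $(M,g)$ is a round sphere.*

The next theorem confirms the failure expected in [11]. Since $\mathcal C_{k-2}$ allows at most two sign changes, it also shows that "once" cannot be replaced by "twice" in Theorem 1 when $l\le k-2$.

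**Theorem 3.** *Let $3\le k\le n$. There are $g_i\in\mathcal C_{k-2}[g_0]$ on $\mathbb S^n$ with $E_j(g_i)\to E_j(g_0)$ for all $j<k$, and $E_k(g_i)\to-\infty$.*

Theorems 1 and 2 both use the following deformation result.

**Theorem 4.** *Let $2\le k\le n$ and $0\le l<k$. Suppose that $k=2$ or that $(M,g)$ is locally conformally flat. Assume one of the following:*

* *(a) $A_g\in\Sigma_{k,l}$ everywhere, and $\mathcal C_k[g]\neq\emptyset$;*
* *(b) $A_g\in\operatorname{int}\Sigma_{k,l}$ everywhere, $2k>n$, and $F_k(g)>0$.*

*Then for every $\eta>0$ there is $\tilde g\in\mathcal C_k[g]$ with $E_k(\tilde g)\le E_k(g)+\eta$ and $E_l(\tilde g)\ge E_l(g)-\eta$.*

The cone $\Sigma_k$ is not convex. The idea behind Theorem 4 is to work in the convex sets $\Gamma_k+[0,t]A_g(x)$, which lie inside it, and to shrink them to $\Gamma_k$ through a family of obstacle problems. The exponential penalization is borrowed from Berman [1], and the test function for the $C^2$ estimate from S. Chen [5]. Theorem 2 needs a second idea: a concave curvature integral that is almost monotone under Ricci flow near its supremum.

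## 2. Preliminaries

### Gårding eigenvalues

We use the following facts about hyperbolic polynomials [8, 18]. For $B\in\operatorname{Sym}(n)$,
$$\sigma_k(B+tI)=\sum_{j=0}^k\tbinom{n-j}{k-j}\sigma_j(B)t^{k-j}=\tbinom nk\prod_{i=1}^k(t+\mu_i(B))$$
with real $\mu_1\le\dots\le\mu_k$. The $\mu_i$ are continuous and positively homogeneous, and $\mu_i(B+cI)=\mu_i(B)+c$. The function $\mu_1$ is concave, $\Gamma_k=\{\mu_1>0\}$, and $\mu_i(B+P)>\mu_i(B)$ for $P\in\Gamma_k$. In particular $\mu_1$ is monotone and $1$-Lipschitz. Comparing coefficients gives $\mu_1(B)\le\frac1n\operatorname{tr}B$.

Descartes' rule of signs is exact for real-rooted polynomials. So the number of sign changes in $1,\sigma_1,\dots,\sigma_k$ equals the number of negative $\mu_i$. Thus $\Sigma_k=\{\mu_2\ge0\}$, which is the second branch of $\sigma_k$ in the terminology of Harvey and Lawson. It follows that
$$\Sigma_{k,l}+\Gamma_k\subset\operatorname{int}\Sigma_{k,l}=\{\mu_2>0\}\cap\Gamma_l,\tag{4}$$
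$$\sigma_k(B)\le\tbinom nk|B|^{k-1}\max(\mu_1(B),0)\qquad\text{for }B\in\Sigma_k.\tag{5}$$
For $k=2$, we have $\mu_2>0$ if and only if $\sigma_1>0$ or $\sigma_2<0$.

### Conformal formulas

Fix a background metric $g$ and put $A=A_g$, $g_u=e^{-2u}g$. Then $A_{g_u}=e^{2u}W[u]$, where
$$W[u]=A+\nabla^2u+du\otimes du-\tfrac12|du|^2g.$$
If $j\le2$ or $g$ is locally conformally flat, then along any path of conformal factors [3, 24]
$$\frac d{dt}E_j(g_u)=-\int\sigma_j(g_u)\,\dot u\,dv_{g_u}=-\int e^{(2j-n)u}\sigma_j(W[u])\,\dot u\,dv_g.\tag{6}$$

Given a nonnegative symmetric tensor $\Phi^{ij}$ with trace $\mathcal T$, set
$$L\phi=\Phi^{ij}\big(\phi_{ij}+2u_i\phi_j-\langle du,d\phi\rangle g_{ij}\big).$$
When $\Phi^{ij}=\partial\Phi/\partial W_{ij}$, this is the linearization of $u\mapsto\Phi(W[u])$.

**Lemma 5** (cf. [5]). *Let $W=W[u]$ satisfy $\operatorname{tr}W\ge-C_0$, and let $H=\Delta u+|du|^2$. Then, with $C=C(g,C_0)$, we have $\frac{n-2}2|du|^2\le\Delta u+C$ and*
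$$LH\ge\Phi^{ij}(\Delta W_{ij}+2u_p\nabla_pW_{ij})+\mathcal T\big(|\nabla^2u|^2-C(1+|\nabla^2u|)\big).$$

*Proof.* The first claim follows from $\operatorname{tr}W=\operatorname{tr}A+\Delta u-\frac{n-2}2|du|^2$. Differentiating $W$ and commuting derivatives gives, up to errors $O(\mathcal T(1+|\nabla^2u|+|du|^2))$,
$$L\Delta u=\Phi^{ij}\Delta W_{ij}-2\Phi^{ij}u_{ip}u_{jp}+\mathcal T|\nabla^2u|^2,$$
$$L|du|^2=2u_p\Phi^{ij}\nabla_pW_{ij}+2\Phi^{ij}u_{ip}u_{jp}.$$
Add these and use the first claim. ∎

**Lemma 6.** *Suppose that $U=\{x:A_g(x)\in\Gamma_k\}$ is nonempty and that $\sigma_k(g)=c\,\sigma_l(g)$ on $U$, where $l<k$ and $c>0$. Then $U=M$.*

*Proof.* On $U$, $\sigma_k$ has a positive lower bound. This is clear for $l=0$. For $l\ge1$ it follows from Maclaurin's inequality $\sigma_k\le C\sigma_l^{k/l}$. Since $\sigma_k=0$ on $\partial\Gamma_k$, the open set $U$ is also closed. ∎

## 3. Proof of Theorem 4

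**Step 1: reduction to the interior.** In case (a), choose $\underline u$ with $W[\underline u]\in\Gamma_k$. For $\theta>0$ put $u=\log(1+\theta e^{\underline u})$ and $\vartheta=1-e^{-u}\in(0,1)$. Then
$$W[u]=(1-\vartheta)A+\vartheta W[\underline u]+\tfrac12\vartheta(1-\vartheta)|d\underline u|^2g,$$
which lies in $\operatorname{int}\Sigma_{k,l}$ by (4). Also $g_u\to g$ smoothly as $\theta\to0$. So in both cases we may assume that, for some $\delta\in(0,1)$,
$$A-2\delta I\in\Sigma_{k,l}\quad\text{everywhere}.\tag{7}$$

Below, $\varepsilon>0$ is small. Constants $C$ may depend on $g$, $\delta$ and $\underline u$, but not on $\varepsilon$ or $t$.

**Step 2: the operator.** For $t\in\mathbb R$ and $W,B\in\operatorname{Sym}(n)$, define
$$m(t,W,B)=\max\big\{\mu_1(W-sB)+\delta s(2-s):\ 0\le s\le\min(1,\max(t,0))\big\}.$$
This function is nondecreasing in $t$ and $W$. It is $1$-Lipschitz in $W$ and in $B$, and $(|B|+2)$-Lipschitz in $t$. It is invariant under simultaneous orthogonal conjugation of $W$ and $B$, and
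$$m(t,W+cI,B)=m(t,W,B)+c,\qquad \mu_1(W)\le m\le\mu_1(W)+|B|+1.\tag{8}$$

We claim that $m-|B|^2/(4\delta)$ is concave in $(W,B)$. Let $s\pm s'$ be maximizers for $(W\pm W',B\pm B')$. By concavity of $\mu_1$, the average of the two values of $m$ is at most
$$\mu_1(W-sB-s'B')+\delta s(2-s)-\delta s'^2\le m(t,W,B)+|s'||B'|-\delta s'^2.$$
Since $|s'||B'|-\delta s'^2\le|B'|^2/(4\delta)$, the claim follows.

Convolve $m$ in $(t,W,B)$ with a nonnegative radial mollifier of radius $\varepsilon^2$, and add $\varepsilon^2\operatorname{tr}W$. Call the result $\Phi$. It is smooth and invariant, $\Phi-|B|^2/(4\delta)$ is concave in $(W,B)$, and
$$\partial_t\Phi\ge0,\qquad(\Phi^{ij})\ge\varepsilon^2I,\qquad\mathcal T=1+n\varepsilon^2,\qquad|\partial_B\Phi|\le1.$$
For $|B|\le\max|A|$ we also have
$$|\Phi-m-\varepsilon^2\operatorname{tr}W|\le C\varepsilon^2.\tag{9}$$
By invariance, $\Phi$ can be evaluated on symmetric tensors and differentiated covariantly. We will solve
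$$\Phi(t,W[u],A)=e^{u/\varepsilon}+\varepsilon,\qquad0\le t\le1.\tag{10}$$

**Step 3: uniform estimates.** Every smooth solution of (10) satisfies
$$u\le C\varepsilon,\qquad|du|+|\nabla^2u|\le C.\tag{11}$$

At a maximum of $u$ we have $W\le A$, so $e^{u/\varepsilon}\le C$. This is the first bound.

By (8)–(10), $\mu_1(W)+\varepsilon^2\operatorname{tr}W\ge-C$. Hence $\operatorname{tr}W\ge-C$, and Lemma 5 applies. Differentiate (10) once and twice. The concavity of $\Phi-|B|^2/(4\delta)$ and the bound on $\partial_B\Phi$ give
$$\Phi^{ij}(\Delta W_{ij}+2u_p\nabla_pW_{ij})\ge\varepsilon^{-1}e^{u/\varepsilon}(\Delta u+2|du|^2)-C(1+|du|).$$
At a positive maximum of $H$, the first term on the right is positive. Lemma 5 then gives $|\nabla^2u|^2\le C(1+|\nabla^2u|)$ at that point. So $H\le C$ on $M$, and the first claim of Lemma 5 bounds $|du|$ and $|\Delta u|$.

It follows that $\mu_1(W)\ge-C$, so $W+C'I\in\Gamma_k\subset\Gamma_2$. On $\Gamma_2$ the norm is bounded by the trace. This proves (11).

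The derivative estimates remain valid if a smooth function $b$ is added to the right side of (10), with $C$ depending also on $\|b\|_{C^2}$. For fixed $\varepsilon$ the equation is uniformly elliptic and concave in $\nabla^2u$. So once $u$ is bounded, the Evans–Krylov and Schauder estimates bound all derivatives. The linearization $L-\varepsilon^{-1}e^{u/\varepsilon}$ is invertible.

**Step 4: the solution at $t=1$.** Taking $s=1$ gives $m(1,A,A)\ge\delta$. So $q:=\Phi(1,A,A)-\varepsilon$ satisfies $\delta/2\le q\le C$.

Add $b=(1-\theta)(q-1)$ to the right side of (10), for $\theta\in[0,1]$. At $\theta=0$, the function $u=0$ is a solution. For every $\theta$, the maximum principle places $e^{u/\varepsilon}$ between the minimum and maximum of $\theta q+1-\theta$. The continuity method therefore gives a solution $u^1$ of (10) at $t=1$, with $|u^1|\le C\varepsilon$. Integrating (6) along the segment from $0$ to $u^1$ and using (11), we get
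$$|E_j(g_{u^1})-E_j(g)|\le C\varepsilon\qquad(j=k,l).\tag{12}$$

**Step 5: monotonicity.** Continue $u^1$ to a smooth family of solutions $u^t$, decreasing $t$ in $[0,1]$ as far as possible. Differentiating (10) gives
$$(L-\varepsilon^{-1}e^{u/\varepsilon})\dot u=-\partial_t\Phi\le0,$$
so $\dot u\ge0$.

In case (a), normalize $\underline u\le-1$. By (8) and (9), $\underline u$ is a strict subsolution of (10) for all $t$ when $\varepsilon$ is small. Hence $u^t\ge\underline u$.

In both cases, (9)–(11) give
$$0<m(t,W,A)\le e^{u/\varepsilon}+2\varepsilon.\tag{13}$$
So at each point there is $s\in[0,t]$ with $P=W-sA+\delta s(2-s)I\in\Gamma_k$. By (4) and (7),
$$W=s(A-2\delta I)+(P+\delta s^2I)\in\Sigma_{k,l}.$$
Thus $\sigma_l(W)\ge0$. By (5), (8), (11) and (13), we also have $\sigma_k(W)\le C(e^{u/\varepsilon}+2\varepsilon)$.

Integrate (6) from $t$ to $1$. Since $\dot u\ge0$, we obtain
$$E_l(g_{u^t})\ge E_l(g_{u^1}),\tag{14}$$
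$$E_k(g_{u^t})-E_k(g_{u^1})\le C\int_M\int_{u^t(x)}^{u^1(x)}e^{(2k-n)y}(e^{y/\varepsilon}+2\varepsilon)\,dy\,dv_g\le C\varepsilon.\tag{15}$$
The last inequality uses $u^1\le C\varepsilon$, together with $u^t\ge\underline u$ in case (a) and $2k>n$ in case (b).

**Step 6: reaching $t=0$.** In case (b), (12) and (15) give $F_k(g_{u^t})\ge F_k(g)/2>0$. By (11), $F_k(g_{u^t})\le Ce^{(2k-n)\max u^t}$. The gradient bound now gives $u^t\ge-C$.

So $u^t$ is bounded in both cases, and by Step 3 the family extends to $t=0$. There (13) says $\mu_1(W)>0$, that is, $g_{u^0}\in\mathcal C_k$. By (12), (14) and (15), $\tilde g=g_{u^0}$ has the required properties when $\varepsilon$ is small. ∎

## 4. Proof of Theorem 1

The function $e_j(r)=E_j(r^2g_0)$ has derivative $F_j(g_0)r^{n-2j-1}>0$. So (1) reads $E_k\ge\Psi(E_l)$, where $\Psi=e_k\circ e_l^{-1}$ is smooth on an open interval and $\Psi'>0$.

Write $g=e^{-2u}g_0$. At a minimum of $u$, $A_g$ is positive definite. Since $\sigma_l(g)\ge0$ everywhere, $F_l(g)>0$. Hence $E_l(g)$ lies in the domain of $\Psi$.

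Take $\tilde g$ from Theorem 4(a) and apply the known inequality in $\mathcal C_k$. For small $\eta$,
$$E_k(g)+\eta\ge E_k(\tilde g)\ge\Psi(E_l(\tilde g))\ge\Psi(E_l(g)-\eta).$$
Letting $\eta\to0$ proves (1).

Suppose that equality holds. The set $U=\{A_g\in\Gamma_k\}$ is nonempty, and small conformal variations supported in $U$ preserve the hypothesis. By (6), $\sigma_k=\Psi'(E_l(g))\,\sigma_l$ on $U$. Lemma 6 gives $g\in\mathcal C_k$, where the equality case is known. ∎

## 5. Three-manifolds

In this section $n=3$. We use the following published results.

* **(TW)** If $(M^3,g)$ is not conformally equivalent to the round sphere, then $\operatorname{osc}u\le C(M,g)$ for all $e^{-2u}g\in\mathcal C_2$ (Trudinger–Wang [23, Theorem A]).
* **(P)** On a complete $n$-manifold with sectional curvature $\ge-1$, the integral of $R$ over any unit ball is at most $C(n)$ (Petrunin [21]).
* **(GV)** If $g\in\mathcal C_2$ and $\sigma_2(g)\ge3/4$ on a closed three-manifold, then $\operatorname{Vol}(g)\le\omega_3$ (Gursky–Viaclovsky [15, Theorem 1.2], based on Bray [2]).
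* **(H)** A Ricci flow on a closed three-manifold with $\operatorname{Ric}>0$ shrinks to a point in finite time, and after volume normalization it converges smoothly to a metric of constant curvature [16]. A closed, convex, $O(3)$-invariant curvature condition that is preserved by the reaction ODE is preserved by the flow [17].
* **(ADT)** If $\operatorname{Ric}\ge0$ on a closed three-manifold, then $\int(R-\bar R)^2\le24\int|\mathring{\operatorname{Ric}}|^2$, where $\bar R$ is the mean of $R$. Equivalently, $F_0F_2\le\frac13F_1^2$ (Andrews; De Lellis–Topping [6]).

On $\Gamma_2$, let $Q=\sigma_2/\sigma_1$. It is concave, since $Q(B)=\sigma_1/3-|\mathring B|^2/(2\sigma_1)$. If $B$ has eigenvalues $\lambda_i$, put $\kappa_i=\sigma_1-\lambda_i$. For $B=A_g$ these are the principal sectional curvatures. We have
$$\sigma_2=\lambda_1\kappa_1+\lambda_2\lambda_3\le\sigma_1\kappa_1-\tfrac34\kappa_1^2,$$
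and likewise for the other indices. Hence
$$\kappa_i>Q>0.\tag{16}$$
The derivative of $Q$ has eigenvalues $(\kappa_i-Q)/\sigma_1$. So it is positive definite, with trace at least $1$.

Define
$$K=\{B\in\Gamma_2:\ Q(B)\ge\tfrac12\}.$$
On $K$ we have $\sigma_1\ge3/2$ and $\sigma_2\ge3/4$, and $K$ is closed and convex. Let $\mathcal K$ be the class of *all* closed Riemannian three-manifolds with $A_g\in K$ everywhere, and put
$$\Lambda=\sup_{\mathcal K}F_1.$$
Members of $\mathcal K$ have sectional curvature at least $1/2$ by (16). So Myers' theorem and (P), after rescaling, give $\Lambda<\infty$. The unit sphere gives $\Lambda\ge\frac32\omega_3$. By (GV), members of $\mathcal K$ have volume at most $\omega_3$.

### 5.1. A conformal step

**Proposition 7.** *Every $g\in\mathcal C_2$ satisfies $2F_1(g)F_2(g)\le\Lambda^2$.*

*Proof.* In the round conformal class this follows from (1), so we may assume that (TW) applies.

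Let $h(s)=s+\log s$, $\Phi=h\circ Q$ and $\beta(u)=h(\frac12e^{-2u})$. Consider the parabolic flow
$$u_t=\Phi(W[u])-\beta(u),\qquad W[u]\in\Gamma_2,\qquad u(0)\equiv c_0\in\mathbb R.\tag{17}$$
Flows of this form appear in [22]. The operator $\Phi$ is concave, and $\mathcal T\ge1$. The speed $u_t$ has the sign of $\sigma_2(g_u)-\frac12\sigma_1(g_u)$. So by (6), $J=F_2+\frac12F_1$ satisfies
$$\frac{dJ}{dt}=\int\big(\sigma_2(g_u)-\tfrac12\sigma_1(g_u)\big)u_t\,dv_{g_u}\ge0.\tag{18}$$
For every choice of $c_0$,
$$J(0)=e^{c_0}F_2(g)+\tfrac12e^{-c_0}F_1(g)\ge\sqrt{2F_1(g)F_2(g)}.$$

*Choice of $c_0$.* Fix $N>0$ with $\frac12e^{-2N}<Q(A)<\frac12e^{2N}$ on $M$. We have $W\ge A$ at a spatial minimum of $u$, and $W\le A$ at a spatial maximum. Hence each of the conditions $\min u>N$ and $\max u<-N$ persists once it holds.

The two sets of $c_0$ for which these conditions are reached are therefore disjoint. They are nonempty, and they are open by continuous dependence on the initial data. Choose $c_0$ in neither set. Then $\min u\le N$ and $\max u\ge-N$ on the whole existence interval, so (TW) gives $|u|\le C$.

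*Second derivatives.* Differentiating (17) and using Lemma 5 gives
$$(L-\partial_t)H\ge\mathcal T\big(|\nabla^2u|^2-C(1+|\nabla^2u|)\big).$$
The maximum principle gives $H\le C$. Since $W\in\Gamma_2$, we obtain $|du|+|\nabla^2u|\le C$, as in Step 3 of §3.

*Uniform parabolicity.* Write $Q=Q(W)$. By concavity of $Q$,
$$Le^{-u}=e^{-u}\Phi^{ij}\big(A-W+\tfrac12|du|^2g\big)_{ij}\ge e^{-u}(1+Q^{-1})(Q(A)-Q).$$
Also $(\partial_t-L)u_t=-\beta'(u)u_t$ and $u_t=\log Q+O(1)$. So $Z=u_t-e^{-u}$ satisfies
$$(\partial_t-L)Z\ge e^{-u}(1+Q^{-1})(Q(A)-Q)-C(1+|\log Q|).$$
The right side is positive when $Q$ is below a fixed positive constant. Thus, at a minimum of $Z$ on $M\times[0,T]$ attained at a positive time, $Q$ is at least that constant. It follows that $Z\ge-C$, and hence $Q\ge c>0$ everywhere.

So $W$ stays in a compact subset of $\Gamma_2$. By Krylov's and Schauder's estimates, the flow exists for all time with uniform bounds on all derivatives. Since $J$ is bounded, there are $t_i\to\infty$ such that $J'(t_i)\to0$ and $g_{u(t_i)}$ converges smoothly to some $\hat g\in\mathcal C_2$. By (18), $\sigma_2(\hat g)=\frac12\sigma_1(\hat g)$. Thus $\hat g\in\mathcal K$, and
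$$\Lambda\ge F_1(\hat g)=J(\hat g)\ge\sqrt{2F_1(g)F_2(g)}.\qquad∎$$

### 5.2. A Ricci flow step

Consider the flow
$$\partial_tg=-2\operatorname{Ric}+4g.\tag{19}$$
Its solutions are $g(t)=e^{4t}\bar g\big((1-e^{-4t})/4\big)$, where $\bar g$ is a Ricci flow. In an evolving orthonormal frame, $\partial_tA=\Delta A+V(A)$. By [17], the reaction ODE $\dot A=V(A)$ is
$$\dot\kappa_1=2(\kappa_1^2+\kappa_2\kappa_3)-4\kappa_1,$$
together with its cyclic permutations. Dots will denote derivatives along this ODE.

Write $a=\sigma_1(A)$ and $b=\sigma_2(A)$. The elementary symmetric functions of the $\kappa_i$ are $2a$, $a^2+b$ and $ab-\sigma_3$. Therefore
$$\dot a=3a^2-b-4a,\qquad\dot b=2a^3-2ab+12\sigma_3-8b.\tag{20}$$

On $K$, define the nonnegative functions
$$x=\tfrac12|\mathring A|^2=\tfrac{a^2}3-b,\qquad z=a-\tfrac32,\qquad D=b-\tfrac a2,$$
and define $f\ge0$ by $D=f+\frac43f^2$. Explicitly,
$$f=\tfrac{\sqrt3}2\sqrt{\sigma_2(A-\tfrac14I)}-\tfrac38.$$
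Since $A-\frac14I\in\Gamma_2$ for $A\in K$, the function $f$ is smooth and concave near $K$.

The identity $x+D=\frac13az=\frac z2+\frac{z^2}3$ gives
$$f\le\tfrac z2,\qquad z^2\le3x+4f^2,\qquad x\le\tfrac13\big(z+\tfrac34\big)^2.\tag{21}$$

**Lemma 8.** *The flow (19) preserves $\mathcal K$. Along it, $G=\int(a+f)\,dv$ satisfies*
$$G'\ge\int\big(\tfrac12x-378f^2\big)dv\ge\int\big(\tfrac16z^2-400f^2\big)dv.\tag{22}$$

*Proof.* We have $\sigma_3=\frac{a^3}{27}-\frac{ax}3+\det\mathring A$. Since $x\le a^2/3$,
$$|\det\mathring A|\le2(x/3)^{3/2}\le\tfrac29ax.$$
Substituting in (20) and using $b\ge a/2$, we find on $K$
$$\dot a=9x+8D,\qquad\dot b\ge\tfrac{16}3zb+\tfrac23ax\ge8(x+D)+\tfrac23ax.$$
Therefore
$$\dot D\ge\big(\tfrac23z+\tfrac92\big)x+4D\ge0.$$
The set $K$ has the smooth boundary $\{D=0\}$, so it is preserved by the ODE. By (H), it is preserved by the flow.

The volume form satisfies $\partial_tdv=(6-R)dv=-4z\,dv$. The diffusion term contributes
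$$-\int\sum_pf''(A)(\nabla_pA,\nabla_pA)\,dv\ge0$$
to $G'$. Hence $G'\ge\int P\,dv$, where
$$P=\dot a+\dot f-4z(a+f)\ge\frac{(\frac23z+\frac92)x}{1+\frac83f}-3x-\Big(4D-\frac{4D}{1+\frac83f}\Big)-4zf.$$

We estimate the terms using (21).

* If $z+\frac34\ge16f$, the first fraction is at least $4x$. Otherwise $4x\le342f^2$. In both cases the fraction is at least $4x-342f^2$.
* The expression in parentheses equals $\frac{32}3fD/(1+\frac83f)$, which is at most $11f^2$.
* We have $4zf\le\frac16z^2+24f^2\le\frac12x+25f^2$.

Thus $P\ge\frac12x-378f^2$. The second inequality in (22) follows from (21). ∎

The negative term in (22) is controlled by Proposition 7, as we now show.

**Proposition 9.** *On $\mathcal K$ we have $G\le\Lambda$. Moreover, $\Lambda=\frac32\omega_3$.*

*Proof.* On $\mathcal K$,
$$G=F_1+\int f,\qquad F_2=\tfrac12F_1+\int f+\tfrac43\int f^2,\qquad\Big(\int f\Big)^2\le F_0\int f^2\le\tfrac23F_1\int f^2.$$
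Proposition 7 therefore gives
$$\Lambda^2\ge2F_1F_2\ge G^2+2F_1\int f^2.\tag{23}$$
In particular, $e:=\Lambda-G\ge0$. By (21), $G\le\frac32F_1$. So if $e\le\Lambda/4$, then $2F_1\ge\Lambda$, and (23) gives $\int f^2\le2e$.

Suppose that $\gamma:=\Lambda-\frac32\omega_3>0$. By (GV) and (21),
$$G=\tfrac32F_0+\int(z+f)\le\tfrac32\omega_3+\tfrac32\int z.$$
If $e\le\gamma/4$, it follows that $\int z\ge\gamma/2$, and hence $\int z^2\ge\gamma^2/(4\omega_3)$. By (22), along the flow
$$e'\le800\,e-\frac{\gamma^2}{24\omega_3}\qquad\text{whenever }e\le\gamma/4.$$

Since $G\ge F_1$, we can choose an initial metric in $\mathcal K$ with $e(0)$ as small as we like. Take $e(0)<\gamma/4$ and $800\,e(0)<\gamma^2/(48\omega_3)$. Then $e'\le-\gamma^2/(48\omega_3)$ for as long as the flow exists.

As $e\ge0$, the maximal existence time is finite. It corresponds to the extinction time of $\bar g$. By (H), $F_1\to0$ at that time, since $F_1$ scales like length. So $G\to0$ and $e\to\Lambda$. This contradicts $e\le e(0)<\Lambda$. ∎

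### 5.3. Proof of Theorem 2

For $g\in\mathcal C_2$, Propositions 7 and 9 give (2). Such a metric has positive curvature by (16). So (ADT) gives
$$F_0F_2^3\le\tfrac13(F_1F_2)^2\le\tfrac{27}{64}\omega_3^4,\tag{24}$$
which is (3).

For general $g$ we may assume $F_2(g)>0$, since otherwise the inequalities hold strictly. Recall that $E_2=-F_2$, $E_1=F_1$ and $E_0=F_0/3$.

* If $R_g>0$, then Theorem 4(b) with $(k,l)=(2,1)$ reduces (2) to $\mathcal C_2$.
* If at each point $R_g>0$ or $\sigma_2(g)<0$, then Theorem 4(b) with $(k,l)=(2,0)$ reduces (3) to $\mathcal C_2$.
* If $R_g\ge0$, then $R_g\not\equiv0$ because $F_2>0$. So the conformal Laplacian has positive first eigenvalue, with eigenfunction $\phi>0$. The metrics $(1+s\phi)^4g$, $s>0$, have positive scalar curvature. Letting $s\to0$ gives (2) and (3).

Suppose that equality holds in (2) or (3). Then $\sigma_2>0$ at some point, and the hypothesis forces $A_g\in\Gamma_2$ there. Consider conformal variations supported in $U=\{A_g\in\Gamma_2\}$. By (6), $\sigma_2=(F_2/F_l)\sigma_l$ on $U$, with $l=1$ for (2) and $l=0$ for (3). Lemma 6 gives $g\in\mathcal C_2$. By (24), equality in (3) implies equality in (2).

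So after scaling, $\sigma_2=\frac12\sigma_1$. Then $f=0$ and $G=F_1=\Lambda$. Since $G\le\Lambda$ along (19), inequality (22) at $t=0$ forces $x=z=0$. Thus $g$ has constant curvature $1$ and volume $\frac23\Lambda=\omega_3$, so it is the unit sphere. Conversely, round spheres give equality. ∎

**Remark.** If $F_2(g)>0$ in Theorem 2, the proof shows that $\mathcal C_2[g]\ne\emptyset$, so $\pi_1(M)$ is finite. Passing to the universal cover replaces $\omega_3$ by $\omega_3/|\pi_1(M)|$ in (2) and (3), with equality exactly for spherical space forms.

## 6. Proof of Theorem 3

Put $\nu=k-2\ge1$, and use stereographic coordinates $(x,y)\in\mathbb R^\nu\times\mathbb R^{n-\nu}$. Note that $n-\nu\ge2$. The metric $v^{-2}g_{\rm euc}$ has Schouten endomorphism
$$B[v]=v\nabla^2v-\tfrac12|\nabla v|^2I.$$
The round metric corresponds to $v_0=\frac12(1+|x|^2+|y|^2)$, and $B[v_0]=\frac12I$. Write $E_j(v)=E_j(v^{-2}g_{\rm euc})$. For compactly supported $\phi$, formula (6) gives
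$$E_j(v+\phi)-E_j(v)=-\int_0^1\!\!\int_{\mathbb R^n}\phi\,\sigma_j(B[v+s\phi])\,(v+s\phi)^{-n-1}\,dx\,dy\,ds.\tag{25}$$

**Step 1: a ridge of codimension $\nu$.** Let $\rho_\eta(x)=(|x|^2+\eta^2)^{1/2}$ for $0<\eta\le1$. Fix $0\le\chi\in C_c^\infty(\mathbb R^n)$ with $\chi=1$ on the ball of radius $2$. Set $v=v_0+\delta\chi\rho_\eta$. Uniformly in $\eta$,
$$B[v]=\tfrac12I+\delta v\chi\nabla^2\rho_\eta+O(\delta).$$
This is positive definite for small $\delta>0$.

The nonzero eigenvalues of $\nabla^2\rho_\eta$ are $\rho_\eta^{-1}$, with multiplicity $\nu-1$, and $\eta^2\rho_\eta^{-3}$. So on $\operatorname{supp}\chi$, along the segment from $v_0$ to $v$, every $|\sigma_j|$ is at most $C\rho_\eta^{1-\nu}(1+\eta^2\rho_\eta^{-3})$. The integral of this function over $\operatorname{supp}\chi$ is bounded independently of $\eta$. By (25),
$$|E_j(v)-E_j(v_0)|\le C\delta\qquad\text{for all }j.\tag{26}$$

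**Step 2: an oscillation along the ridge.** Fix nonzero, nonnegative smooth functions $\theta$ on $\mathbb R^\nu$ and $\zeta$ on $\mathbb R^{n-\nu}$, supported in the unit balls. With $X=x/\eta$ and $Y=(y_1,y_2)/\eta$, set
$$\phi=\alpha\eta\,\zeta(y)\,\theta(X)\,p(Y),\qquad p(Y)=\cos Y_1+\cos Y_2+\cos(Y_1+Y_2),$$
where $0<\alpha\le\delta$. If $c_1,c_2,c_3$ denote the three cosines, then $\det\nabla^2p=c_1c_2+c_1c_3+c_2c_3$. So $p\det\nabla^2p$ has mean value $3/4$.

On $\operatorname{supp}\phi$, for $0\le s\le1$,
$$\eta B[v+s\phi]=v_0(0,y)\Big[\delta\nabla_X^2\rho_1+s\alpha\zeta(y)\nabla^2_{X,Y}(\theta p)\Big]+O(\eta),\tag{27}$$
where the matrices are extended by zero to size $n\times n$.

For $|X|\le1$, the matrices $\nabla^2_X\rho_1$ are nonnegative of rank $\nu$, so they form a compact subset of $\Gamma_\nu$. Hence $B[v+\phi]\in\Gamma_{k-2}$ everywhere, provided $\alpha$ and $\eta$ are small in terms of $\delta$.

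The support of $\phi$ has volume $O(\eta^{k-2})$. So (25) and (27) give
$$|E_j(v+\phi)-E_j(v)|\le C\alpha\eta^{k-1-j}\le C\alpha\qquad(j<k).\tag{28}$$

The bracket in (27) is supported in a $k\times k$ block. Its $\sigma_k$ is the determinant of that block, which by the Schur complement formula equals
$$\delta^\nu\det(\nabla_X^2\rho_1)\,(s\alpha\zeta\theta)^2\det\nabla^2p+O(\alpha^3).$$
Insert this in (25), substitute $x=\eta X$, and average over the fast variable $Y$. We obtain
$$\limsup_{\eta\to0}\ \eta\big(E_k(v+\phi)-E_k(v)\big)\le-c\,\delta^\nu\alpha^3+C_\delta\alpha^4,$$
where
$$c=\frac14\int\theta^3\det(\nabla_X^2\rho_1)\,dX\int\zeta^3\,v_0(0,y)^{k-n-1}dy>0.$$
For $\alpha$ small in terms of $\delta$, this upper bound is negative. By (26), $E_k(v+\phi)\to-\infty$ as $\eta\to0$.

Finally, take $\delta_i\to0$, choose $\alpha_i\le\delta_i$ as above, and then choose $\eta_i$ so small that $E_k\le-i$. By (26) and (28), the resulting metrics have the required properties. ∎

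## References

1. R. Berman, *From Monge–Ampère equations to envelopes and geodesic rays in the zero temperature limit*, Math. Z. 291 (2019).
2. H. Bray, *The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature*, thesis, Stanford, 1997.
3. S. Brendle, J. Viaclovsky, *A variational characterization for $\sigma_{n/2}$*, Calc. Var. PDE 20 (2004).
4. S.-Y. A. Chang, P. Yang, *The inequality of Moser and Trudinger and applications to conformal geometry*, Comm. Pure Appl. Math. 56 (2003).
5. S.-y. S. Chen, *Local estimates for some fully nonlinear elliptic equations*, Int. Math. Res. Not. (2005).
6. C. De Lellis, P. Topping, *Almost-Schur lemma*, Calc. Var. PDE 43 (2012).
7. R. Frank, J. Peteranderl, *The sharp $\sigma_2$-curvature inequality on the sphere in quantitative form*, arXiv:2412.12819.
8. L. Gårding, *An inequality for hyperbolic polynomials*, J. Math. Mech. 8 (1959).
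9. Y. Ge, G. Wang, *On a conformal quotient equation II*, Comm. Anal. Geom. 21 (2013).
10. Y. Ge, G. Wang, *A new conformal invariant on 3-dimensional manifolds*, Adv. Math. 249 (2013).
11. Y. Ge, G. Wang, W. Wei, *Optimal geometric inequalities and fully nonlinear conformal flows*, arXiv:2609.11421.
12. Y. Ge, G. Wang, W. Wei, *The $\sigma_k$-Yamabe problem revisited*, arXiv:2605.05414.
13. P. Guan, J. Viaclovsky, G. Wang, *Some properties of the Schouten tensor and applications to conformal geometry*, Trans. Amer. Math. Soc. 355 (2003).
14. P. Guan, G. Wang, *Geometric inequalities on locally conformally flat manifolds*, Duke Math. J. 124 (2004).
15. M. Gursky, J. Viaclovsky, *Volume comparison and the $\sigma_k$-Yamabe problem*, Adv. Math. 187 (2004).
16. R. Hamilton, *Three-manifolds with positive Ricci curvature*, J. Differential Geom. 17 (1982).
17. R. Hamilton, *Four-manifolds with positive curvature operator*, J. Differential Geom. 24 (1986).
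18. F. R. Harvey, H. B. Lawson, *Gårding's theory of hyperbolic polynomials*, Comm. Pure Appl. Math. 66 (2013).
19. T. König, J. Peteranderl, *An almost-almost-Schur lemma on the 3-sphere*, arXiv:2510.25723.
20. J. Peteranderl, *The sharp $\sigma_k$-curvature inequality on locally conformally flat manifolds in quantitative form*, arXiv:2609.13133.
21. A. Petrunin, *An upper bound for the curvature integral*, St. Petersburg Math. J. 20 (2009).
22. W. Sheng, N. Trudinger, X.-J. Wang, *The Yamabe problem for higher order curvatures*, J. Differential Geom. 77 (2007).
23. N. Trudinger, X.-J. Wang, *On Harnack inequalities and singularities of admissible metrics in the Yamabe problem*, Calc. Var. PDE 35 (2009).
24. J. Viaclovsky, *Conformal geometry, contact geometry, and the calculus of variations*, Duke Math. J. 101 (2000).
25. W. Wu, *Rigidity, sharp inequalities, and stability for $\sigma_2$-curvature by a reference curvature technique*, arXiv:2609.10523.
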